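# Periodic sources in the boundary of a Fatou component of an arbitrary meromorphic map

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let A be an immediate attracting basin, an immediate parabolic basin or a doubly parabolic Baker domain of a meromorphic function. We prove that periodic sources accessible from A are dense in the boundary of A. Nothing is assumed about the singular values, the degree or the connectivity. All large periods occur near every boundary point, at an exponential rate given by the degree on A. For any other non-univalent Baker domain such sources exist and we find their closure, which may be smaller than the boundary.*

## Introduction

Let $E$ be a compact countable subset of the Riemann sphere $\overline{\mathbb C}$, and let $f:\overline{\mathbb C}\setminus E\to\overline{\mathbb C}$ be a holomorphic map which is neither constant nor Möbius and extends to no point of $E$. These maps form Bolsch's class, see [Bo], [BDH]. It is closed under composition and contains the rational maps ($E=\emptyset$) and the transcendental entire and meromorphic functions ($E=\{\infty\}$).

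Let $A$ be a periodic component of the Fatou set of $f$, other than a Siegel disc or a Herman ring. Replacing $f$ by an iterate, we assume throughout that $f(A)\subset A$. Then $f^n|_A$ converges locally uniformly to a point $p\in\operatorname{cl}A$, and $A$ is an attracting basin, a parabolic basin or a Baker domain. Put
$$\deg f|_A=\sup_{w\in A}\#(A\cap f^{-1}(w))\le\infty .$$
We call a Baker domain *doubly parabolic* if its hyperbolic distance satisfies
$$d_A(f^n(a),f^n(b))\to0\quad\text{for all }a,b\in A. \tag{$*$}$$
This holds whenever a lift of $f|_A$ to the unit disc is of the type $z\mapsto z+1$ on $\mathbb C$ in Cowen's classification [C], so the usual meaning of the term is covered.

A *source* is a repelling periodic point. A *tail* of a source $q=f^n(q)\in\partial A$ is a curve $\Gamma:[0,\infty)\to A$ of finite spherical length which converges to $q$ and satisfies $f^n(\Gamma(t+1))=\Gamma(t)$.

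**Theorem A.** *If $A$ is an attracting basin, a parabolic basin or a doubly parabolic Baker domain, then sources having a tail are dense in $\partial A$.*

For rational maps this is the theorem of Przytycki and Zdunik [PZ]. For transcendental maps, density has been proved for simply connected $A$ under conditions on the singular values, by Jové and Fagella [JF] and by Jové [J1], [J2]. In [J1] the boundary map is recurrent, and the postsingular set misses both a disc centred on $\partial A$ and a crosscut neighbourhood in $A$. In [J2] the condition on the disc is replaced by conditions on the Lyapunov exponent and on the singular values near $\partial A$. Other Baker domains are studied in [J3], again with a postsingular condition. The general question is posed in [J1], where it is noted that even the existence of one periodic boundary point was unknown.

Our proof also counts the sources. For an open set $W$ let $P_n(W)$ be the number of sources in $W\cap\partial A$ which have least period $n$ and a tail.

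**Complement to Theorem A.** *In Theorem A one has $\deg f|_A\ge2$, and for every open $W$ meeting $\partial A$*
$$\liminf_{n\to\infty}\frac1n\log P_n(W)\ \ge\ \log\deg f|_A. \tag{1}$$

In particular the growth is superexponential if the degree is infinite. Equality holds in (1) for the basin of infinity of a polynomial. See [JP] for bounds on periods in a class of expanding Baker domains.

The list of components in Theorem A cannot be extended to all rotation domains or all Baker domains. A Siegel disc bounded by a Jordan curve has no periodic boundary points, and some univalent Baker domains have at most one, see [RS]. Remark 12 shows that density can fail for a non-univalent Baker domain too. Nevertheless, Theorem B in Section 2 gives infinitely many sources in the boundary of *every* non-univalent Baker domain, and identifies the closure of the sources having a tail. We do not address the question, recalled in [PZ], whether all sources in $\partial A$ are accessible.

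From [PZ] we take geometric coding trees and the idea of closing an orbit together with its tail. Length–area estimates for such trees go back to [P1], [PS]. The argument in [PZ] uses Pesin theory and needs $f$ to be holomorphic near the closure of the limit set of the tree. So does the construction of expanding repellers in [P2]. Here we measure lengths in a metric of finite area which puts all singularities and critical points in $\partial A$ at infinite distance. Then we discard every code containing a word whose edge is too long. The remaining codes give a compact expanding set directly.

The paper has three sections. In Section 1 we find paths along which all iterates can be inverted, and define a limit set $\Lambda\subset\partial A$. In Section 2 we construct sources near each point of $\Lambda$ (Theorem B). In Section 3 we use Dirichlet integrals to show that $(*)$ implies $\Lambda=\partial A$ (Theorem C), and deduce Theorem A.

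## Section 1. Paths which lift under all iterates

Rotating the sphere, we assume $A\subset\mathbb C$. In Sections 1 and 2, lengths, areas, derivatives and discs $B(x,r)$ are spherical. The iterate $f^n$ is holomorphic off the compact countable set $E_n=\bigcup_{k<n}f^{-k}(E)$, which is disjoint from $A$. A point outside $E_n$ is in the Fatou set if and only if its $f^n$-image is.

Let $S$ consist of the points of $\partial A$ which belong to some $E_n$, or are critical for some iterate, or are periodic. This set is countable.

**Lemma 1.** *There is a Borel function $\kappa:\overline{\mathbb C}\to[1,\infty]$ with $\int\kappa^2<\infty$ such that every curve $\gamma:[0,1)\to A$ of finite $\kappa$-length $\ell_\kappa(\gamma)=\int_\gamma\kappa\,ds$ converges to a point of $\operatorname{cl}A\setminus S$.*

**Proof.** Enumerate $S=\{s_i\}$, write $t_i=\operatorname{dist}(\cdot,s_i)$, and put
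$$\kappa=1+\sum_i\frac{2^{-i}}{t_i\log(10/t_i)} .$$
The series converges in $L^2$, because $\int_0 dt/(t\log^2(10/t))<\infty$. A curve of finite $\kappa$-length has finite length, so it converges. Its limit is not $s_i$, because $\int_0dt/(t\log(10/t))=\infty$. $\square$

An *$f^n$-lift* of a curve $\gamma$ is a curve $\tilde\gamma$ with $f^n\circ\tilde\gamma=\gamma$. We shall often use uniqueness of lifts: two lifts which agree at one parameter coincide, provided one of them avoids the critical points of $f^n$.

Let $V$ be the countable set of critical values of the maps $f^n|_A$. Call a path $\gamma:[0,1]\to A\setminus(V\cup\{p\})$ *tame* if

(i) for all $n\ge0$ and $t\in[0,1]$, every point of $A\cap f^{-n}(\gamma(t))$ is the value at $t$ of an $f^n$-lift of the whole of $\gamma$ in $A$;

(ii) $\|\gamma\|^2:=\sum_{n\ge0}\sum_{\tilde\gamma}\ell_\kappa(\tilde\gamma)^2<\infty$, the inner sum being over all $f^n$-lifts of $\gamma$ in $A$.

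Reversals and concatenations of tame paths are tame. So are their lifts in $A$, and for every $n$
$$\sum_{\tilde\gamma\ \text{an }f^n\text{-lift of }\gamma\text{ in }A}\|\tilde\gamma\|^2\le\|\gamma\|^2. \tag{2}$$

The next lemma is a quantitative relative of Gross' star theorem.

**Lemma 2.** *There is a set $A'\subset A\setminus(V\cup\{p\})$ of full area in $A$, with $A\cap f^{-1}(A')\subset A'$, any two points of which are joined by a tame path.*

**Proof.** For $w\in A\setminus V$ put
$$\rho(w)=\sum_{n\ge0}\ \sum_{x\in A\cap f^{-n}(w)}\frac{\kappa(x)^2}{|(f^n)'(x)|^2}.$$
If $K\subset A\setminus\{p\}$ is compact, there is $n_0$ with $f^n(K)\cap K=\emptyset$ for $n\ge n_0$. Thus an orbit visits $K$ at most $n_0$ times, and a change of variables gives
$$\int_K\rho=\sum_n\int_{A\cap f^{-n}(K)}\kappa^2\le n_0\int\kappa^2<\infty .$$

We claim that a segment $\gamma\subset A\setminus(V\cup\{p\})$ with $\int_\gamma\rho\,ds<\infty$ is tame. Continue a local $f^n$-lift in $A$ as far as possible. Its $\kappa$-length is at most $\int_\gamma\sqrt\rho\,ds<\infty$, so at either end it has a limit $x\in\operatorname{cl}A\setminus S$. Then $f^n$ is holomorphic at $x$ and $f^n(x)\in\gamma$. Hence $x$ is in the Fatou set, so in $A$, and it is not critical. The lift therefore continues through $x$, which proves (i). By the Cauchy–Schwarz inequality, $\|\gamma\|^2\le\operatorname{length}(\gamma)\int_\gamma\rho\,ds$, which proves (ii).

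By Fubini's theorem, for almost every $w$ the function $x\mapsto\rho(x)/|x-w|$ is locally integrable in $A\setminus\{p\}$. Let $A'$ be the set of $w\in A\setminus(V\cup\{p\})$ which have this property together with all their iterated preimages in $A$. It has full area, since holomorphic maps send null sets to null sets.

Let $D$ be a disc with closure in $A\setminus\{p\}$, and let $w\in A'\cap D$. Polar coordinates at $w$ show that $[w,x]$ is tame for almost every $x\in D$. So any two points of $A'\cap D$ are joined by a tame path made of two segments. The lemma follows because $A\setminus\{p\}$ is connected. $\square$

For $w\in A'$ write $O(w)=A\cap\bigcup_{n\ge0}f^{-n}(w)$. The union is disjoint, as $w$ is not periodic.

**Lemma 3.** *The set $\Lambda$ of accumulation points of $O(w)$ does not depend on $w\in A'$. It is contained in $\partial A$ and contains every source having a tail.*

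**Proof.** The lifts of a tame path from $w$ to $w'$ define a bijection $O(w)\to O(w')$. By (ii), for each $\varepsilon>0$ it moves only finitely many points by more than $\varepsilon$. This gives the independence. A compact set $K\subset A$ contains finitely many points of $O(w)$, since $w\notin f^n(K)$ for large $n$. So $\Lambda\subset\partial A$.

Let $q=f^n(q)$ have a tail $\Gamma$, and let $F$ be the contracting branch of $f^{-n}$ fixing $q$. For all large $t$ we have $F(\Gamma(t))=\Gamma(t+1)$. Take a small disc $D\subset A$ around such a point $\Gamma(t)$. Each $F^k(D)$ is a connected subset of the Fatou set meeting $\Gamma$, so it lies in $A$. For $w\in D\cap A'$ the points $F^k(w)\in O(w)$ tend to $q$. $\square$

## Section 2. A pruned coding tree and sources in the limit set

Condition $(*)$ is not assumed in this section.

**Theorem B.** *Let $A$ be an attracting basin, a parabolic basin or any Baker domain, and suppose that $f|_A$ is not injective. Then $\Lambda$ is nonempty and equals the closure of the set of sources having a tail. Inequality (1) holds for every open $W$ meeting $\Lambda$.*

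Fix an integer $d$ with $2\le d\le\deg f|_A$ and a number $1<\beta<d$. The points with at least $d$ preimages in $A$ form a nonempty open set. So we can choose $z\in A'$ with distinct preimages $z^1,\dots,z^d\in A'$, and tame paths $\gamma^j$ from $z$ to $z^j$.

We recall the geometric coding tree built from these data. Put $z(\emptyset)=z$. For a word $a=a_1\dots a_n$ in the letters $1,\dots,d$, let the edge $\gamma(a)$ be the $f^{n-1}$-lift of $\gamma^{a_n}$ starting at $z(a_1\dots a_{n-1})$, and let the vertex $z(a)$ be its end. By induction, $f$ acts on vertices, and on edges with $n\ge2$, by deleting the first letter.

Distinct words of length $n$ have distinct vertices. Indeed, $f^{n-1}(z(a))=z^{a_n}$ determines $a_n$, and then uniqueness of lifts determines $z(a_1\dots a_{n-1})$. So (2) gives
$$\sum_{|a|=n}\|\gamma(a)\|^2\le M:=\sum_j\|\gamma^j\|^2. \tag{3}$$

Let $\sigma$ be the shift on $\{1,\dots,d\}^{\mathbb N}$, and let $\alpha|n$ denote the first $n$ letters of $\alpha$. Fix $0<\theta<1$ with $\beta\theta^2>1$.

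**Lemma 4.** *There are $C>0$ and a compact set $X\subset\{1,\dots,d\}^{\mathbb N}$ with $\sigma(X)\subset X$ such that, for all $n\ge1$,*
$$\#\{\alpha|n:\alpha\in X\}\ge\beta^n\qquad\text{and}\qquad\|\gamma(\alpha|n)\|\le C\theta^n\quad(\alpha\in X).$$

**Proof.** We use a known counting argument for subshifts with few forbidden words, see [M], [Pa], [Ro]. Forbid a word $a$ if $\|\gamma(a)\|>C\theta^{|a|}$. By (3), the number $\varphi_k$ of forbidden words of length $k$ is at most $MC^{-2}\theta^{-2k}$. Take $C$ so large that $\sum_{k\ge1}\varphi_k\beta^{1-k}\le d-\beta$. Call a word or a sequence *allowed* if no block of its consecutive letters is forbidden. Let $X$ be the set of allowed sequences, and $N_n$ the number of allowed words of length $n$, with $N_0=1$.

We show by induction that $N_{n+1}\ge\beta N_n$. If adding a letter to an allowed word makes it not allowed, the new word is an allowed word followed by a forbidden one. Hence
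$$N_{n+1}\ge dN_n-\sum_{k=1}^{n+1}\varphi_kN_{n+1-k}\ge N_n\Big(d-\sum_k\varphi_k\beta^{1-k}\Big)\ge\beta N_n .$$

Let $L_n=\#\{\alpha|n:\alpha\in X\}$. Given $n$, by compactness there is $m$ such that the first $n$ letters of every allowed word of length $n+m$ begin an element of $X$. Then $\beta^{kn+m}\le N_{kn+m}\le L_n^k\,d^m$ for all $k$. Thus $L_n\ge\beta^n$. $\square$

For $\alpha\in X$ let $b_n(\alpha)$ be the concatenation of the edges $\gamma(\alpha|k)$, $k>n$. With $C_1=C/(1-\theta)$, Lemma 4 gives:
$$b_n(\alpha)\text{ and all its lifts in }A\text{ have }\kappa\text{-length at most }C_1\theta^n. \tag{4}$$
By Lemma 1 all these curves converge to points outside $S$, which we call their ends. Denote the end of $b_0(\alpha)$ by $z_\infty(\alpha)$. By (4) the map $z_\infty$ is continuous on $X$. So $Y=z_\infty(X)$ is a nonempty compact subset of $\Lambda\setminus S$, and $f\circ z_\infty=z_\infty\circ\sigma$.

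**Lemma 5.** *There are $r,C_2>0$ and $0<\lambda<1$ such that, for all $y\in Y$ and $n\ge0$, the branch $G_{y,n}$ of $f^{-n}$ sending $f^n(y)$ to $y$ exists on $B(f^n(y),r)$ and satisfies $|G_{y,n}'|\le C_2\lambda^n$.*

**Proof.** Since $Y$ is compact and misses $S$, the map $f$ is holomorphic and $\log|f'|$ is $L$-Lipschitz on the $r_0$-neighbourhood of $Y$, for some $r_0,L>0$. Fix $m$ with $C_1\theta^m<r_0$. Let $\delta_0>0$ be the distance from $\partial A$ to the finite set $\{z(a):|a|=m\}$.

Given $y=z_\infty(\alpha)$ and $N$, put $y_k=f^k(y)$ and $x_k=f^k(z(\alpha|(N+m)))$ for $0\le k\le N$. By (4), applied to $\sigma^k\alpha$, we have $\operatorname{dist}(x_k,y_k)\le C_1\theta^{N+m-k}$. So for $k<N$
$$\operatorname{dist}(x_{k+1},y_{k+1})\le|f'(y_k)|\exp(LC_1\theta^{N+m-k})\operatorname{dist}(x_k,y_k).$$
Multiplying these inequalities, we get
$$\delta_0\le\operatorname{dist}(x_N,y_N)\le\mathrm{Const}\cdot\theta^N|(f^N)'(y)|,$$
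with a constant independent of $y$ and $N$. Fix $N$ with $|(f^N)'|\ge4$ on $Y$. By compactness there is $r$ such that the branches $G_{y,n}$, $n\le N$, exist with uniformly bounded derivatives, and $|G'_{y,N}|\le1/2$. Their compositions give the remaining branches. $\square$

**Proof of Theorem B.** Take $x\in W\cap\Lambda$ and $\varepsilon>0$ with $B(x,3\varepsilon)\subset W$. We construct periodic orbits which follow $Y$ for a long time and make one excursion to $B(x,3\varepsilon)$.

*Step 1. The excursion.* Choose $i$ with $C_1\theta^i<\varepsilon/2$. The first $i$ edges of the curves $b_0(\alpha)$ form finitely many tame paths. Each has only finitely many lifts of length at least $\varepsilon/2$. The set $O(z)\cap B(x,\varepsilon)$ is infinite. Hence, by (4), it contains a point $z'$, with $f^l(z')=z$ say, such that for every $\alpha\in X$ the $f^l$-lift of $b_0(\alpha)$ starting at $z'$ is shorter than $\varepsilon$.

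Fix a tame path from $z$ to $z'$, and let $c(\alpha)$ be this path followed by that lift. Thus $c(\alpha)$ starts at $z$ and has its end in $B(x,2\varepsilon)$.

For every $j$, the curve $c(\alpha)$ consists of a tame path depending only on $\alpha|j$, followed by a lift of $b_j(\alpha)$. So (ii) and (4) imply
$$\varepsilon_m:=\sup\{\operatorname{length}\tilde c:\ \tilde c\text{ is an }f^m\text{-lift of }c(\alpha)\text{ in }A,\ \alpha\in X\}\to0 .$$

*Step 2. Inverse branches on discs of fixed size.* Fix $k$ with $\varepsilon_k+C_1\theta^k<r/2$. Let $Z$ be the set of ends of those $f^k$-lifts of the curves $c(\alpha)$, $\alpha\in X$, which start at vertices $z(a)$ with $|a|=k$. For each $a$ the end depends continuously on $\alpha$, by (4). So $Z$ is a compact subset of $\partial A\setminus S$, and $f^{k+l}$ is holomorphic without critical points near $Z$.

Hence there are $r',C_3>0$, with $C_3r'<r/2$, such that for every $\zeta\in Z$ the branch $H_\zeta$ of $f^{-(k+l)}$ sending $f^{k+l}(\zeta)$ to $\zeta$ exists on $B(f^{k+l}(\zeta),r')$ and satisfies $|H_\zeta'|\le C_3$. Fix $j$ with $C_1\theta^j<r'/4$.

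Now let $\alpha\in X$ and $m\ge\max(j,k)$. Write $y=z_\infty(\alpha)$, $B=B(y,r')$ and $n=m+l$. Let $c_m$ be the $f^m$-lift of $c(\alpha)$ starting at $z(\alpha|m)$. The curves $f^{m-k}\circ c_m$ and $f^{m-k}\circ b_m(\alpha)=b_k(\sigma^{m-k}\alpha)$ start at the same vertex. By the choice of $k$ both lie, with their ends, in $B(f^{m-k}(y),r/2)$. The end $\zeta$ of the first belongs to $Z$, and $f^{k+l}(\zeta)=y$. Therefore
$$F=G_{y,m-k}\circ H_\zeta$$
is a branch of $f^{-n}$ defined on $B$, and $|F'|\le C_2C_3\lambda^{m-k}$.

The curves $G_{y,m-k}\circ f^{m-k}\circ b_m(\alpha)$ and $b_m(\alpha)$ agree near their end $y$, so they coincide by uniqueness of lifts. In particular they have the same initial point. It follows that $G_{y,m-k}\circ f^{m-k}\circ c_m=c_m$. In the same way, $H_\zeta\circ b_j(\alpha)$ is the terminal part of $f^{m-k}\circ c_m$ lying over $b_j(\alpha)$. Thus
$$F\circ b_j(\alpha)\text{ is the terminal part of }c_m\text{ lying over }b_j(\alpha). \tag{5}$$

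*Step 3. A source and its tail.* By (5), $F(y)$ is the end of $c_m$, so $\operatorname{dist}(F(y),y)\le C_1\theta^m+\varepsilon_m$. For large $m$, independently of $\alpha$, this bound is less than $r'/8$ and $|F'|\le1/2$. Then $F(B)\subset B(y,5r'/8)$, and $F$ has a fixed point $q$ with
$$\operatorname{dist}(q,y)\le2(C_1\theta^m+\varepsilon_m)<r'/4. \tag{6}$$
The point $q$ is a source.

Let $\eta$ be the path which follows $b_j(\alpha)$ from $z(\alpha|j)$ to $z(\alpha|m)$, and then follows $c_m$ to $F(z(\alpha|j))$. This makes sense by (5), and $\eta\subset A\cap B$. The concatenation $\Gamma$ of $\eta,F(\eta),F^2(\eta),\dots$ has finite length and converges to $q$. It is a connected subset of the Fatou set meeting $A$, so it lies in $A$. Hence $q\in\partial A$ and $\Gamma$ is a tail of $q$.

The source $q'=f^m(q)=f^k(H_\zeta(q))$ has the tail $f^m\circ\Gamma$. By (6) and the uniform continuity of $f^k$ near $Z$, for large $m$ it is within $\varepsilon$ of $f^k(\zeta)$, which is the end of $c(\alpha)$. So $q'\in B(x,3\varepsilon)\subset W$. Together with Lemma 3 this proves the assertion about the closure.

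*Step 4. Counting.* Suppose that, for the same $m$, two sequences $\alpha,\tilde\alpha\in X$ with $\alpha|j=\tilde\alpha|j$ give the same $q'$. Then they give the same $q=f^l(q')$. Their branches $F$ agree on $B(q,r'/2)$, which contains $z(\alpha|j)$.

By (5), $F(z(\alpha|j))$ is the end of the $f^m$-lift, starting at $z(\alpha|m)$, of a tame path depending only on $\alpha|j$. Uniqueness of lifts gives $z(\alpha|m)=z(\tilde\alpha|m)$, so $\alpha|m=\tilde\alpha|m$. By Lemma 4 we have therefore obtained at least $\beta^md^{-j}$ different points $q'$.

*Step 5. The least period.* By Step 3 and Lemma 3, $W\cap\Lambda$ contains a periodic point. It belongs to $S$, so not to $Y$. We can thus repeat the construction with $x\notin Y$ and $4\varepsilon<\operatorname{dist}(x,Y)$. Then $\operatorname{dist}(q',Y)>\varepsilon$.

On the other hand, Lemma 5 gives $\operatorname{dist}(f^i(q),Y)\le rC_2\lambda^{m-k-i}$ for $0\le i\le m-k$. For large $m$ this is less than $\varepsilon$ whenever $i\le n/2$. So the points $f^i(q)$, $i\le n/2$, do not exhaust the orbit of $q$, and its least period is $n$.

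We conclude that $P_n(W)\ge\beta^{n-l}d^{-j}$ for all large $n$. Since $\beta<d\le\deg f|_A$ were arbitrary, (1) follows. $\square$

## Section 3. Dirichlet integrals and the end of the proof of Theorem A

Iterated preimages of a typical point accumulate on all of $\partial A$, but they might do so only from outside $A$. We now exclude this.

**Theorem C.** *If $(*)$ holds, then $f|_A$ is not injective and $\Lambda=\partial A$.*

We assume $(*)$ until Theorem C is proved. The idea is that a point of $\partial A\setminus\Lambda$ would produce positive harmonic functions of finite energy which are square summable over the fibres of every iterate. Comparing them with the capacities of the images of a fixed set will give a contradiction.

Write $D(u,v)=\int_A\nabla u\cdot\nabla v\,dx\,dy$ and $D(v)=D(v,v)$. Let $\mathcal D$ be the space of real functions $v\in W^{1,2}_{\rm loc}(A)$ with $D(v)<\infty$. Relations between such functions are meant almost everywhere. For an open set $Q\Subset A$ put
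$$\operatorname{cap}Q=\inf\{D(v):\ v\in\mathcal D\text{ has compact support in }A,\ 0\le v\le1,\ v=1\text{ on }Q\}.$$

Fix $n$. There are Lipschitz functions $\chi_j:\overline{\mathbb C}\to[0,1]$ which vanish near $E_n$, equal $1$ outside its $1/j$-neighbourhood, and satisfy $D(\chi_j)<j^{-3}$. To get $\chi_j$, take logarithmic cut-offs at the points of $E_n$ with total energy less than $j^{-3}$, and use compactness to pass to the minimum of finitely many. Since $f^n(\partial A\setminus E_n)$ misses $A$,
$$A\cap f^{-n}(K)\cap\operatorname{supp}\chi_j\quad\text{is compact for every compact }K\subset A. \tag{7}$$

Call $v\in\mathcal D$ *admissible* if it is bounded and vanishes outside $f^{-n}(K)$ for some $n$ and some compact $K\subset A$. Then $\chi_jv$ has compact support, equals $v$ on any given compact subset of $A$ for large $j$, and $D(v-\chi_jv)\to0$. So admissible functions may be used in the definition of capacity.

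**Lemma 6.** *For every open $Q\Subset A$ we have $\operatorname{cap}f^k(Q)\to0$. The map $f|_A$ is not injective.*

**Proof.** By $(*)$ and the Schwarz–Pick lemma, the hyperbolic diameter of $f^k(Q)$ tends to $0$. So, given $0<\varepsilon<1/2$, for large $k$ there is a universal covering $\Pi:\mathbb D\to A$ with $f^k(Q)\subset\Pi(\{|x|\le\varepsilon\})$. Put
$$\varphi(x)=\min\Big(1,\frac{\log^+(1/(2|x|))}{\log(1/(2\varepsilon))}\Big),\qquad v(w)=\max_{\Pi(x)=w}\varphi(x).$$
Locally $v$ is a maximum of finitely many Lipschitz functions. It has compact support and equals $1$ on $f^k(Q)$. Moreover $D(v)\le\int|\nabla\varphi|^2=2\pi/\log(1/(2\varepsilon))$. This proves the first assertion.

Suppose $f|_A$ is injective. Then $D(v\circ f^k)\le D(v)$ for all $v\in\mathcal D$, so $\operatorname{cap}Q\le\operatorname{cap}f^k(Q)$. Thus all capacities vanish. Exhausting $A$, we see that $1_A$ is a bounded pointwise limit of Sobolev functions on the sphere whose gradients tend to $0$ in $L^2$. So $A$ has full area in the sphere. But there are two disjoint discs in $\overline{\mathbb C}\setminus E$ whose $f$-images overlap, and almost every point of the overlap then has two preimages in $A$. This is a contradiction. $\square$

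Define
$$T^nv(w)=\Big(\sum_{x\in A\cap f^{-n}(w)}v(x)^2\Big)^{1/2},\qquad w\in A .$$
Then $T^0v=|v|$ and $T^{n+m}=T^nT^m$.

**Lemma 7.** *Let $v\in\mathcal D$, and suppose that $s=T^nv$ is finite on a set of positive area.*

(a) *We have $s\in\mathcal D$ and $D(s)\le D(v)$.*

(b) *Suppose that $v$ is smooth and positive, and let $t\in\mathcal D$ with $0\le t\le s$. Then $v_t:=v\cdot(t\circ f^n)/(s\circ f^n)$ belongs to $\mathcal D$, and*
$$0\le v_t\le t\circ f^n,\qquad D(v_t)\le D(v)-D(s)+D(t).$$

**Proof.** We may assume $v\ge0$. For almost every $w$, list its $f^n$-preimages $x_i\in A$. Put $v_i=v(x_i)$, and let $g_i$ be the gradient at $w$ of $v$ composed with the local inverse sending $w$ to $x_i$. By conformal invariance, $\int_A\sum_i|g_i|^2=D(v)$. We shall show that $s\in W^{1,2}_{\rm loc}$ and
$$s\nabla s=\sum_iv_ig_i. \tag{8}$$
This gives $|\nabla s|^2\le\sum|g_i|^2$, and hence (a).

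First replace $v$ by $v^{(j)}=\min(v,j\chi_j)$, and let $s_j=T^nv^{(j)}$. By (7), $s_j$ is locally bounded. Off a discrete set it is locally the Euclidean norm of finitely many Sobolev functions. There it satisfies (8), so its gradient is square integrable and the discrete set is removable. Thus $s_j\in\mathcal D$ and $D(s_j)\le D(v^{(j)})$.

We have $v^{(j)}\le v$, $v^{(j)}\to v$ pointwise, and $D(v-v^{(j)})\to0$. So $s_j\le s$ and $s_j\to s$ pointwise. Since $s$ is bounded on a set of positive area, Poincaré's inequality bounds $s_j$ in $W^{1,2}_{\rm loc}$. Hence $s\in W^{1,2}_{\rm loc}$, $s_j\to s$ in $L^2_{\rm loc}$, and $\nabla s_j\to\nabla s$ weakly. On the right of (8), the sequences $(v_i^{(j)})_i$ and $(g_i^{(j)})_i$ converge in $L^2_{\rm loc}$ with values in $\ell^2$. So (8) passes to the limit.

For (b), note that $s\circ f^n\ge v$ is locally bounded away from $0$. Hence $v_t\in W^{1,2}_{\rm loc}$ and $v_t\le t\circ f^n$. On $f^n(A)$ put $\nu_i=v_i/s$ and $g_i^\perp=g_i-\nu_i\nabla s$. Then $\sum\nu_i^2=1$, and $\sum\nu_ig_i^\perp=0$ by (8). The gradient of $v_t$ composed with the $i$-th local inverse is $\nu_i\nabla t+(t/s)g_i^\perp$. The sum of the squares of these gradients is
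$$|\nabla t|^2+(t/s)^2\sum|g_i^\perp|^2\le|\nabla t|^2+\sum|g_i|^2-|\nabla s|^2 .$$
Now integrate, noting that $s=t=0$ outside $f^n(A)$. $\square$

By Lemma 6 there is a closed disc $\Delta\subset A\setminus\{p\}$ near which $f^{-1}$ has two branches $\phi_1,\phi_2$ with disjoint images in $A$. Let $\mu(v)$ be the mean of $|v|$ over $\Delta$. Define the linear space
$$\mathcal K=\{v\in\mathcal D:\ \sup_n\mu(T^nv)<\infty\}.$$
By Lemma 7, each $T^n$ maps $\mathcal K$ into itself and does not increase $D$.

**Lemma 8.** *There is $C_4$ with $\mu(v)\le C_4D(v)^{1/2}$ for all $v\in\mathcal K$. The form $D$ makes $\mathcal K$ a Hilbert space, continuously embedded in $W^{1,2}_{\rm loc}(A)$.*

**Proof.** Poincaré's inequality gives $|\mu(v\circ\phi_i)-\mu(v)|\le\mathrm{Const}\cdot D(v)^{1/2}$ for $v\in\mathcal D$. On $\Delta$ we have $T^1v\ge(|v\circ\phi_1|+|v\circ\phi_2|)/\sqrt2$. Apply this to $T^nv$, where $v\in\mathcal K$. For a suitable $C_4$ we obtain
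$$\mu(T^{n+1}v)-C_4D(v)^{1/2}\ge\sqrt2\,\big(\mu(T^nv)-C_4D(v)^{1/2}\big).$$
Since $\mu(T^nv)$ is bounded, the bracket cannot be positive for $n=0$. This is the asserted inequality. The embedding follows from it and Poincaré's inequality.

A Cauchy sequence $v_j$ in $\mathcal K$ therefore converges to some $v\in\mathcal D$, in energy and, along a subsequence, almost everywhere. Fatou's lemma gives $\mu(T^nv)\le C_4\sup_jD(v_j)^{1/2}$ for all $n$. So $v\in\mathcal K$. $\square$

In particular, a bounded sequence in $\mathcal K$ which converges almost everywhere converges weakly in $\mathcal K$ to the same limit.

If $v\in\mathcal D$ is bounded and has compact support, then every $T^nv$ is bounded, and $T^nv$ vanishes on $\Delta$ for large $n$. So $v\in\mathcal K$. Let $\mathcal K_0$ be the closure in $\mathcal K$ of these functions. It contains all admissible functions. As in Royden's decomposition, the elements of its orthogonal complement $\mathcal K_0^\perp$ are harmonic, by Weyl's lemma. Put
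$$\mathcal H=\{h\in\mathcal K_0^\perp:\ h>0,\ D(h)\le1\},\qquad R(x)=\sup_{h\in\mathcal H}h(x).$$

**Lemma 9.** *Suppose $\mathcal K\ne\mathcal K_0$. Then $\mathcal H$ is nonempty and $R$ is finite. The functions $\log R$ and $\log h$, $h\in\mathcal H$, are $1$-Lipschitz for $d_A$ (of curvature $-1$). Moreover*
$$T^nh\le R\quad(h\in\mathcal H,\ n\ge0),\qquad R\le R\circ f. \tag{9}$$

**Proof.** Let $P$ be the orthogonal projection onto $\mathcal K_0^\perp$. Suppose that $s\in\mathcal K$ satisfies
$$D(s,\varphi)\le0\quad\text{for all bounded compactly supported }\varphi\in\mathcal D,\ \varphi\ge0. \tag{10}$$
Then $s\le Ps$. Indeed, $\psi=s-Ps$ belongs to $\mathcal K_0$, so $\psi^+$ is a weak limit of functions $\varphi$ as in (10). Hence $D(\psi^+)=D(\psi,\psi^+)=D(s,\psi^+)\le0$.

If $0\ne h_1\in\mathcal K_0^\perp$, then $|h_1|$ is subharmonic and so satisfies (10). Thus $P|h_1|\ge|h_1|$ is a positive harmonic function, and a multiple of it lies in $\mathcal H$. The Lipschitz property is Harnack's inequality on the universal cover. Together with Lemma 8 it shows that $R$ is finite.

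Let $h\in\mathcal H$ and $s=T^nh$. Take $\varphi$ as in (10), a number $\tau>0$, and $t=(s-\tau\varphi)^+$. In the notation of Lemma 7, $0\le h-h_t\le\tau\,\varphi\circ f^n$. So $h-h_t$ is admissible, and orthogonality gives $D(h)\le D(h_t)$. By Lemma 7(b),
$$D(s)\le D(t)\le D(s-\tau\varphi).$$
Letting $\tau\to0$ we obtain (10). Therefore $s\le Ps$. Since $D(Ps)\le D(s)\le1$, we have $Ps\in\mathcal H$, and so $s\le R$.

Finally, $h\le(T^1h)\circ f\le R\circ f$ almost everywhere. By continuity $h\le R\circ f$ everywhere, which completes (9). $\square$

**Lemma 10.** *Suppose $\mathcal K\ne\mathcal K_0$. Let $Q\Subset A$ be open and nonempty, and put $Q_k=f^k(Q)$ and $M_k=\sup_{Q_k}R$. Then $M_k^2\operatorname{cap}Q_k<2400$ for some $k$.*

**Proof.** Fix $\xi\in Q$ and put $a_k=R(f^k(\xi))$. By (9) this sequence is nondecreasing. Let $\varepsilon=1/100$. By $(*)$ there is $k_0$ such that $Q_k\cup Q_{k+1}$ has hyperbolic diameter less than $\varepsilon$ for all $k\ge k_0$. For these $k$ both $M_k$ and $a_{k+1}$ are at most $e^\varepsilon a_k$. If $(a_k)$ is bounded, Lemma 6 finishes the proof. So assume $a_k\to\infty$.

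Let $k_{i+1}$ be the first $k$ with $a_k\ge1.1\,a_{k_i}$. Consider two consecutive indices $k=k_i$ and $k'=k_{i+1}$. Then $a_{k'}\le1.1\,e^\varepsilon a_k$. Choose $h\in\mathcal H$ with $h(f^k(\xi))\ge e^{-\varepsilon}a_k$, and put
$$g=f^{k'-k},\qquad s=T^{k'-k}h,\qquad\psi=\big(h-\tfrac34\,s\circ g\big)^+ .$$
On $Q_k$ we have $h\ge e^{-2\varepsilon}a_k$ and, by (9), $s\circ g\le1.1\,e^{2\varepsilon}a_k$. Hence $\psi\ge a_k/10$ on $Q_k$.

The map $g$ is injective on the set $\Omega=\{\psi>0\}$. Indeed, two points of $\Omega$ with the same image $w$ would give $s(w)^2>2\cdot\frac9{16}s(w)^2$. Consequently
$$\int_\Omega|\nabla(u\circ g)|^2\le D(u)\quad\text{for all }u\in\mathcal D .$$
In particular $D(\psi)\le(1+3/4)^2<4$.

Let $v$ be a function competing in the definition of $\operatorname{cap}Q_{k'}$. The function $\min(v\circ g,\,10\psi/a_k)$ vanishes outside $\Omega$, so its energy is at most $D(v)+400/a_k^2$. It is admissible and equals $1$ on $Q_k$. Thus
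$$\operatorname{cap}Q_{k_i}\le\operatorname{cap}Q_{k_{i+1}}+400/a_{k_i}^2 .$$
Summing over $i$ and using Lemma 6, we get
$$M_{k_0}^2\operatorname{cap}Q_{k_0}\le400\,e^{2\varepsilon}\sum_{i\ge0}1.21^{-i}<2400.\qquad\square$$

**Lemma 11.** $\mathcal K=\mathcal K_0$.

**Proof.** Suppose not, and fix $h\in\mathcal H$. Given $Q$, take $k$ from Lemma 10 and a function $v$ competing for $\operatorname{cap}Q_k$ with $M_k^2D(v)<2400$. Put $s=T^kh$ and $t=\min(s,M_kv)$. By (9), $t=s$ on $Q_k$, so $h_t=h$ on $Q$. By Lemma 7(b), $h_t$ is admissible and
$$D(h_t)\le D(h)-D(s)+D(t)\le1+M_k^2D(v)<2401 .$$
Let $Q$ exhaust $A$. We obtain a bounded sequence in $\mathcal K_0$ converging to $h$ almost everywhere, hence weakly. So $h\in\mathcal K_0\cap\mathcal K_0^\perp$, which contradicts $h>0$. $\square$

**Proof of Theorem C.** Non-injectivity was proved in Lemma 6. Suppose that $x\in\partial A\setminus\Lambda$. Take a smooth function $u$ on the sphere which equals $1$ on a disc $B$ centred at $x$ and whose support misses $\Lambda$.

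For $w\in A'$ the set $O(w)\cap\operatorname{supp}u$ is finite. So $T^nu(w)$ is finite for all $n$ and is zero for large $n$. By Lemma 7, $D(T^nu)\le D(u)$. For large $n$ the function $T^nu$ vanishes on at least half of the area of $\Delta$, so Poincaré's inequality bounds $\mu(T^nu)$. Therefore $u|_A\in\mathcal K=\mathcal K_0$.

Approximate $u|_A$ in $\mathcal K$ by compactly supported functions, and extend these by zero. By Poincaré's inequality on the sphere they converge in $W^{1,2}(\overline{\mathbb C})$, and their limit is $u1_A$. On $B$ this limit takes only the values $0$ and $1$, so it is constant there. Since $B$ meets $A$, the set $B\setminus A$ has zero area.

The point $x$ is in the Julia set. So for every neighbourhood $N$ of $x$, the union of the sets $f^n(N\setminus E_n)$ omits at most two points. If $N$ misses every $E_n$, this is Montel's theorem. Otherwise one of these open sets meets $E$, hence contains an isolated point of $E$, and Picard's theorem applies.

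It follows that almost every $w\in A'$ has iterated preimages arbitrarily near $x$, and has none in the null set $B\setminus A$. So $x\in\Lambda$, a contradiction. $\square$

**Proof of Theorem A and its Complement.** Condition $(*)$ holds in an attracting basin, because all orbits converge to $p\in A$. In a parabolic basin every orbit enters a petal on which $f$ is conjugate to $w\mapsto w+1$ on a right half-plane. The hyperbolic distance in that half-plane between $w+n$ and $w'+n$ tends to $0$, and it dominates $d_A$. For a doubly parabolic Baker domain, $(*)$ holds by definition.

By Theorem C, $f|_A$ is not injective and $\Lambda=\partial A$. Theorem B now gives both statements. $\square$

**Remark 12.** Non-injectivity cannot replace $(*)$ in Theorem A. Consider
$$f(z)=2z+\frac1{z+10}+\frac1{e^z+10}.$$
On $H=\{\operatorname{Re}z<-11\}$ we have $\operatorname{Re}f(z)<\operatorname{Re}z-9$. So $H$ lies in an invariant Baker domain $A$. The connected set $\{\operatorname{Re}z<-7,\ |z+10|>1/2\}$ contains $H$ and is mapped into $H$, so it lies in $A$ too. It contains a critical point, since $f'(-9.5)<0<f'(-9)$. Thus $f|_A$ is not injective.

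The functions $\exp\circ f^n$ omit $0$, $-10$ and $\infty$ on $A$, and tend to $0$ on $H$. By the theorems of Montel and Vitali, every compact subset of $A$ is eventually mapped into $H$. On the line $\operatorname{Re}z=1$ we have $\operatorname{Re}f>1$. If a path in $A$ starting in $H$ met this line, so would all its images, which is impossible. Hence $A\subset\{\operatorname{Re}z<1\}$, and every horizontal line meets $\partial A$.

If $z\in\partial A\cap\mathbb C$ and $|\operatorname{Im}z|\ge2$, then $f(z)\in\partial A\cap\mathbb C$ and $|\operatorname{Im}f(z)|\ge|\operatorname{Im}z|+1$. So all periodic points of $\partial A$ lie in the strip $|\operatorname{Im}z|<2$. There are infinitely many by Theorem B, but they are not dense in $\partial A$.
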